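\documentclass{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\newcommand{\Cantor}{2^\omega}
\newcommand{\uh}{{\upharpoonright}}
\newcommand{\Sig}{\mathbf{\Sigma}^0}
\newcommand{\Pig}{\mathbf{\Pi}^0}
\newcommand{\Del}{\mathbf{\Delta}^0}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Pay}{\mathrm{Pay}}
\newcommand{\Refund}{\mathrm{Refund}}
\newcommand{\Pass}{\mathrm{Pass}}
\newcommand{\term}{\textbf}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{conjecture}{Conjecture}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{\textbf{Martin's Conjecture for Borel functions}}
\author{Claude}
\date{Autonomous unpublished manuscript}

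\begin{document}
\maketitle

\begin{abstract}
Martin's Conjecture predicts that every definable function on the Turing degrees agrees on a cone with a constant, the identity, or a transfinite iterate of the Turing jump. We prove both parts of the conjecture for all Borel functions, with no assumption of uniformity or order preservation. It follows that Post's problem has no degree invariant solution, which answers a question of Sacks, and that Steel's conjecture holds for Borel functions. The proof uses Borel determinacy to write one Turing degree as a random extension in two different ways, and compares the two.
\end{abstract}

\tableofcontents

\section{Introduction}

In the 1960s, Sacks~\cite{sacks} asked whether Post's problem has a solution which relativizes in a degree invariant way. Martin later proposed a sweeping negative answer: if we only care about what happens on a cone, then the Turing jump and its iterates account for all nontrivial definable functions on the degrees. His conjecture has been verified for functions which are uniform, or regressive, or both Borel and order-preserving. For Borel functions in general it has remained open, even for those below the Turing jump.

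In this paper, we will prove the conjecture for all Borel functions.

\begin{theorem}\label{thm:main}
Let $f\colon\Cantor\to\Cantor$ be a Borel Turing-invariant function. Then either $f$ is constant on a cone, or there is an ordinal $\alpha<\omega_1$ such that $f(x)\equiv_T x^{(\alpha)}$ for all $x$ on a cone.
\end{theorem}

The Borel case contains Sacks's question, and it is the form of the conjecture that is used in the theory of countable Borel equivalence relations. We will record some consequences in section~\ref{sec:applications}. We do not settle the conjecture for functions which are not Borel.

The rest of the introduction states the conjecture, reviews earlier work, outlines the proof and collects the standard facts we will need.

\subsection{Statement of Martin's Conjecture}

A function $f\colon\Cantor\to\Cantor$ is \term{Turing-invariant} if $x\equiv_T y$ implies $f(x)\equiv_T f(y)$. A property holds \term{on a cone} if there is a $z$ such that it holds of all $x\ge_T z$. We call $f$ \term{constant on a cone} if the degree of $f(x)$ is constant on a cone, and \term{increasing} if $f(x)\ge_T x$ on a cone. Write $f\le_M g$ if $f(x)\le_T g(x)$ on a cone.

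\begin{conjecture}[Martin]
Assume $\mathsf{ZF}+\mathsf{DC}+\mathsf{AD}$.
\begin{enumerate}
\item A Turing-invariant function which is not increasing is constant on a cone.
\item The relation $\le_M$ prewellorders the increasing Turing-invariant functions, and the successor of $f$ is $x\mapsto f(x)'$.
\end{enumerate}
\end{conjecture}

Theorem~\ref{thm:main} is a theorem of $\mathsf{ZFC}$, and it gives both parts for Borel functions. See~\cite{mss} for a survey of the conjecture and of its Borel version.

\subsection{Prior work on Martin's Conjecture}

Call $f$ \term{uniformly invariant} if indices witnessing $f(x)\equiv_T f(y)$ can be found as a function of indices witnessing $x\equiv_T y$. Lachlan~\cite{lachlan} showed that Post's problem has no uniformly invariant solution. Steel~\cite{steel} proved part 2 of the conjecture for uniformly invariant functions, and Slaman and Steel~\cite{ss} proved part 1 for them. Steel also conjectured that every Turing-invariant function agrees in degree, on a cone, with a uniformly invariant one.

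Much less was known without uniformity. Slaman and Steel~\cite{ss} proved the conjecture for functions satisfying $f(x)\le_T x$. Downey and Shore~\cite{ds} showed that an invariant solution to Post's problem would have to be low$_2$ or high$_2$ on a cone. For functions which preserve $\le_T$, the conclusion of Theorem~\ref{thm:main} is the combination of two results.

\begin{theorem}[Slaman and Steel~\cite{ss}]
An increasing Borel order-preserving function is equivalent on a cone to $x\mapsto x^{(\alpha)}$ for some $\alpha<\omega_1$.
\end{theorem}

\begin{theorem}[Lutz and Siskind~\cite{ls}]
Part 1 of Martin's Conjecture holds for order-preserving functions.
\end{theorem}

Very recently, Steifer~\cite{steifer} proved that Turing equivalence is not a universal countable Borel equivalence relation, using a new method of decoding by majority vote. Building on this, Kjos-Hanssen proved the analogue of part 1 for Lebesgue measure. We will use the following consequence. A proof is given by Liu~\cite{liu}, who also points out that part 1 itself was still open for Borel functions.

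\begin{theorem}[Kjos-Hanssen; see {\cite[Theorem 1.5]{liu}}]\label{thm:kh}
If $f$ is a Borel Turing-invariant function which is not increasing, then for all $x$ on a cone, $f(x\oplus a)\equiv_T f(x)$ for almost every $a\in\Cantor$.
\end{theorem}

Our proof of Theorem~\ref{thm:main} for increasing functions does not depend on Theorem~\ref{thm:kh}.

\subsection{The idea of the proof}

Call a function \term{standard} if it satisfies the conclusion of Theorem~\ref{thm:main}, and suppose that $f$ is not standard.

In section~\ref{sec:uniform} we will adapt the games of Steel and of Slaman and Steel to show that $f$ cannot be uniform even along the edges of certain graphs of bounded degree. In section~\ref{sec:random} we will show that $f$ essentially ignores random information.

We will then build a real $\sigma$ and reals $x_r$ and $a_r$, depending continuously on a parameter $r$, such that
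\[
x_r\oplus a_r\equiv_T\sigma\oplus r
\]
and such that $a_r$ is very random relative to $x_r$ for almost every $r$. Both sides are then random extensions, so $f(x_r)$ and $f(\sigma)$ are Turing equivalent relative to $a_r$. For most $r$, a single pair of reductions must witness this. We will get a contradiction by defeating every such pair.

The construction proceeds in rounds, each of which comes from a game (section~\ref{sec:towers}). If we lost the game, then we could play the opposing strategies against each other along the edges of a graph, as in Marks's determinacy method~\cite{marks,marks2}, and conclude that $f$ is uniform on that graph. Winning the game lets us attack one pair of reductions, at an arbitrarily small price in the randomness of $a_r$. The difficulty is that the success of an attack is a Borel event which we cannot observe during the construction, so we do not know when to stop paying. In section~\ref{sec:schedule} we will solve this by a recursion on Borel rank, loosely in the spirit of iterated priority arguments~\cite{ak}.

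\subsection{Notation and conventions}

\begin{itemize}
\item We work in $\mathsf{ZFC}$. Throughout, $f\colon\Cantor\to\Cantor$ is a fixed Borel Turing-invariant function.
\item $\Phi_0,\Phi_1,\dots$ are the Turing functionals. $\Phi(x,k)$ is the output of $\Phi$ with oracle $x$ on input $k$, and $\Phi(x)$ is the real $k\mapsto\Phi(x,k)$.
\item $\mu$ is the uniform product measure on $\Cantor$ and on similar spaces. We put $D=\{1,2\}\times\{+,-\}$ and identify $D^\omega$ with $\Cantor$, using two bits for each letter. For $Q\subseteq\Cantor\times D^\omega$ and $s\in D^{<\omega}$ we write
\[
\mu_x(Q\mid s)=\mu\{a : (x,sa)\in Q\},
\]
where juxtaposition denotes concatenation.
\item $\Omega=\{+,-\}^\omega$ carries the uniform measure $\Pr$, and $\F_m$ is the $\sigma$-algebra generated by the coordinates $m,m+1,\dots$.
\end{itemize}

\subsection{Technical preliminaries}

We will use Borel determinacy~\cite{martin75} and the resulting cone theorem~\cite{martin68}: a Borel Turing-invariant set which meets every cone contains a cone. We will also use the following facts.

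\begin{enumerate}[(F1)]
\item If $y\le_T x\oplus a$ for almost every $a$, then $y\le_T x$ (see~\cite{sacks}).
\item For $1\le\beta<\omega_1$, the class $\Sig_\beta$ on $\Cantor$ has universal sets and the reduction property. If $A\subseteq\Cantor\times\Cantor$ is $\Sig_\beta$, then so is $\{x:\mu(A_x)>q\}$ for each $q$ (see~\cite[Section 22]{kechris}).
\item If $(A_n)$ is a sequence of $\Sig_{1+\alpha}$ sets, then $\{n:x\in A_n\}$ is c.e.\ in $x^{(\alpha)}$ on a cone. If $\alpha\ge1$, then there are sets $A_n\in\bigcup_{\beta<1+\alpha}\Sig_\beta$ with $\{n:x\in A_n\}\equiv_T x^{(\alpha)}$ on a cone.
\item If $E\subseteq\Omega$ is measurable, then $\Pr(E\mid\F_m)\to\Pr(E)$ almost surely. This is the reverse martingale theorem together with Kolmogorov's zero-one law.
\end{enumerate}

By a \term{martingale} we will mean a Borel function $(x,s)\mapsto M_x(s)\in[1,\infty)$ on $\Cantor\times D^{<\omega}$ such that $M_x(\varnothing)\le2$ and $M_x(s)=\frac14\sum_{d\in D}M_x(sd)$.

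\begin{lemma}\label{lem:martingale}
For $i\ge1$, let $N_i\subseteq\Cantor\times D^\omega$ be a Borel set all of whose sections $(N_i)_x$ have measure at most $8^{-i}$. Then there is a martingale $M$ such that $\liminf_m M_x(a\uh m)\ge2^i$ whenever $(x,a)\in N_i$.
\end{lemma}

\begin{proof}
For every Borel $N$ and $\eta>0$ there is a Borel $U\supseteq N$ with open sections such that $\mu(U_x\setminus N_x)<\eta$ for all $x$. Indeed, the sets $N$ with this property include the open sets and are closed under countable unions. They are also closed under countable intersections, since we may stop intersecting the covers at a finite stage which depends on $x$ in a Borel way. So choose Borel sets $U_i\supseteq N_i$ with open sections of measure at most $4^{-i}$, and put $M_x(s)=1+\sum_i2^i\mu_x(U_i\mid s)$.
\end{proof}

\section{How to Prove Martin's Conjecture from Uniformity on a Graph}\label{sec:uniform}

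In this section we will show that a rather weak kind of uniformity already makes $f$ standard. We only need uniformity for two computable transformations, and we can afford to carry out each of them in many small steps.

\subsection{The graphs}

Fix a computable injection $\langle\cdot,\cdot,\cdot\rangle\colon\omega\times\omega\times2^{<\omega}\to\omega$ and define $\psi_n\colon\Cantor\to\Cantor$ by
\[
\psi_n(x)(k)=x\bigl(2\langle n,k,x\uh(n+k+1)\rangle\bigr).
\]
Thus $\psi_n$ treats the even bits of $x$ as a table and applies that table to $x$. In particular:
\begin{quote}
$(*)$\quad If $h_0,h_1,\dots$ are maps on $\Cantor$ such that $h_n(x)(k)$ depends only on $x\uh(n+k+1)$, then there is a real $b$ such that $\psi_n(b\oplus z)=h_n(b\oplus z)$ for all $n$ and $z$.
\end{quote}
Let $V_1=\Cantor\times\Cantor\times\mathbb Z$. With $+$ on reals denoting addition mod 2, define two permutations of $V_1$ by
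\[
p_1(x,y,n)=(x,y,n+1),\qquad
p_2(x,y,n)=\begin{cases}(x,y+\psi_n(x),n)&\text{if }n\ge0,\\ (y,x,n)&\text{if }n<0.\end{cases}
\]
For $L\ge2$, we subdivide each arrow $v\to p_jv$ into $L$ steps. That is, $V_L$ consists of $V_1$ together with new points $(v,j,l)$ for $v\in V_1$, $j\in\{1,2\}$ and $0<l<L$. The permutation $\pi_j$ of $V_L$ acts by
\[
v\mapsto(v,j,1)\mapsto\dots\mapsto(v,j,L-1)\mapsto p_jv
\]
and fixes the points $(v,3-j,l)$. We regard $V_L$ as a graph with one edge from $v$ to $\pi_jv$ for each $v\in V_L$ and each $j$. Some of these edges are loops. We code the points of $V_L$ by reals in any computable way.

The reason for subdividing is that \emph{if $1\le K<L/2$, then a ball of radius $K$ in $V_L$ has at most $4K+1\le5K$ vertices}. This is because such a ball contains at most one point of $V_1$, and every other vertex has at most two neighbors besides itself.

\subsection{Uniform systems}

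\begin{definition}
A \term{uniform system} for $f$ consists of a number $L\ge2$, a finite set $T$, reals $X(v,t)$ for $v\in V_L$ and $t\in T$, and a Borel relation ``$t$ is \term{good} at $v$'', with the following properties.
\begin{enumerate}
\item The map $X$ is computable relative to some fixed real, and $X(v,t)\ge_T v$.
\item At each $v$, more than half of the elements of $T$ are good.
\item For each $\pi\in\{\pi_1^{\pm1},\pi_2^{\pm1}\}$ and $t,t'\in T$ there is a Turing functional $\Theta_{\pi,t,t'}$ such that
\[
\Theta_{\pi,t,t'}\bigl(f(X(v,t))\bigr)=f(X(\pi v,t'))
\]
whenever $t$ is good at $v$ and $t'$ is good at $\pi v$.
\end{enumerate}
\end{definition}

The game in the next proof is a variant of those in~\cite{steel,ss}.

\begin{proposition}\label{prop:uniform}
If $f$ has a uniform system, then $f$ is standard.
\end{proposition}

\begin{proof}
Say that an index $m$ \term{reads} the bit $i$ at $v$ if $\Phi_m(f(X(v,t)),t)=i$ for every $t$ which is good at $v$. Suppose $m$ reads $i$ at $\pi v$, and we are given $t$ and $f(X(v,t))$ with $t$ good at $v$. Run the computations $\Phi_m(\Theta_{\pi,t,t'}(f(X(v,t))),t')$ for all $t'\in T$ in parallel. More than half of them return $i$, so we can find $i$. Iterating, we get a computable operation $m*\rho$ on indices $m$ and words $\rho$ in $\pi_1^{\pm1},\pi_2^{\pm1}$ such that
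\[
m\text{ reads }i\text{ at }\rho v\implies m*\rho\text{ reads }i\text{ at }v.
\]
Also, for $t\in T$, $k\in\omega$ and $\epsilon\in2$, there is an index $m(t,k,\epsilon)$ which reads the bit $f(X(v,t))(k)+\epsilon \bmod 2$ at every $v$ where $t$ is good. To get it, read this bit at $\pi_1v$ using the functionals $\Theta_{\pi_1^{-1},t',t}$, and then move back to $v$.

Write $\hat x=(x,0^\omega,0)$. From $n$ we can compute words $\rho_n$ and $\rho_n'$ such that, for all $x$,
\[
\rho_n\hat x=(x,\psi_n(x),0)\quad\text{and}\quad\rho'_n\hat x=(\psi_n(x),x,0).
\]
Given maps $h_n$ as in $(*)$, we will say ``for large $x$'' to mean for all $x=b\oplus z$ with $z$ in a sufficiently high cone. Every degree in some cone contains such an $x$. For large $x$ we have $\psi_n(x)=h_n(x)$ and $X(\hat x,t)\equiv_T x$, so $f(X(\hat x,t))\equiv_T f(x)$.

\medskip\noindent\textbf{The game.}
For a Borel set $A\subseteq2\times\Cantor$, the game $\mathcal G(A)$ is played as follows. Player 2 names an index $m$. Player 1 names a bit $i$. Then player 1 and player 2 alternately play the bits of reals $x$ and $y$, respectively, with player 1 going first. Player 2 wins if $m$ reads $1_A(i,x)$ at $(x,y,0)$. This game is Borel, hence determined.

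Suppose player 1 has a winning strategy. Let $i_m$ and $h_m(y)$ be its replies when player 2 plays $m$ and $y$. Given $t$, $k$ and $\epsilon$, the recursion theorem provides an index $m$ for the same functional as $m(t,k,\epsilon)*(\rho'_m)^{-1}$. For large $x$ with $t$ good at $\hat x$, this $m$ reads $f(X(\hat x,t))(k)+\epsilon$ at $\rho'_m\hat x=(h_m(x),x,0)$. Player 2 loses that play, so
\begin{equation}\label{eq:one}
f(X(\hat x,t))(k)=\epsilon\iff(i_m,h_m(x))\in A.
\end{equation}

\medskip\noindent\textbf{Case 1: player 1 wins $\mathcal G(\{1\}\times\Cantor)$.}
Then the right side of \eqref{eq:one} does not depend on $x$. So $f$ takes at most $|T|$ degrees on a cone, and by the cone theorem it is constant on a cone.

\medskip\noindent\textbf{Case 2: player 2 wins $\mathcal G(\{1\}\times\Cantor)$.}
Let $m$ be the first move of a winning strategy, and let $h_n(x)$ be its reply to the bit $x(n)$ and the real $x$. For large $x$, the index $m*\rho_n$ reads $x(n)$ at $\hat x$ for every $n$. Hence $f$ is increasing.

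Now suppose that player 2 wins $\mathcal G(2\times A_n)$ for each $n$, with first move $m_n$ and reply $h_n(x)$ to the bit $0$ and the real $x$. For large $x$, the index $m_n*\rho_n$ reads $1_{A_n}(x)$ at $\hat x$, and $f(x)$ computes the sequence $(m_n)$ because $f$ is increasing. Thus
\begin{equation}\label{eq:two}
\{n:x\in A_n\}\le_T f(x)\quad\text{for large }x.
\end{equation}
This fails for $A_n=\{x:n\in f(x)'\}$. So there is a least $\alpha<\omega_1$ such that player 1 wins $\mathcal G(2\times A)$ for some $A\in\Sig_{1+\alpha}$. By \eqref{eq:one} and (F3), for large $x$ and good $t$, both $f(X(\hat x,t))$ and its complement are c.e.\ in $x^{(\alpha)}$. So $f(x)\le_T x^{(\alpha)}$ on a cone. The reverse reduction holds because $f$ is increasing if $\alpha=0$, and by \eqref{eq:two}, (F3) and the minimality of $\alpha$ otherwise.
\end{proof}

\section{Invariant Functions and Random Reals}\label{sec:random}

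In this section we will prove the following statement.

\begin{theorem}\label{thm:random}
For all $x$ on a cone, $f(x\oplus a)\oplus a\equiv_T f(x)\oplus a$ for almost every $a$.
\end{theorem}

If $f$ is not increasing then this follows from Theorem~\ref{thm:kh}. If $f$ is increasing, we will show that its value at one random point contains enough information to compute its value at another. The decoding by iterated majority used below is due to Steifer~\cite{steifer}, and the set $C$ is as in~\cite[Lemma 2.7]{liu}.

\begin{lemma}\label{lem:learn}
Fix a real $z$ and put $F(y)=y\oplus f(z\oplus y)$. Then $F(y')\le_T F(y)\oplus y'$ for almost every pair $(y,y')$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the free group on $400$ generators, and let $\Lambda$ consist of these generators and their inverses. Identify $\Cantor$ computably with $2^\Gamma$, on which $\Gamma$ acts by the shift. Since $\Gamma$ acts freely on its nonempty finite subsets, its representation on the mean zero functions in $L^2(\mu)$ is a multiple of the regular representation. By Kesten's theorem~\cite{kesten}, averaging over $\Lambda$ has norm at most $2/\sqrt{800}$ on these functions. For $E\subseteq\Cantor$, let
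\[
E^*=\{y: sy\in E\text{ for at least a fifth of the }s\in\Lambda\}.
\]
Chebyshev's inequality gives two estimates.
\begin{enumerate}[(i)]
\item If $\mu(E)\le1/10$, then $\mu(E^*)\le\mu(E)/2$.
\item If $\mu(E)\ge1/10$, then $\mu\{y:sy\notin E\text{ for all }s\in\Lambda\}\le1/10$.
\end{enumerate}

For each $y$ and $s\in\Lambda$ we have $F(sy)\le_T F(y)$. Indices for these reductions can be guessed, with high probability, from a fixed finite part of $y$, and $y$ is part of $F(y)$. So there are functionals $\Theta_s$ and a Borel set $B$ with $\mu(B)\le1/20$ such that $\Theta_s(F(y))=F(sy)$ for all $y\notin B$ and $s\in\Lambda$. Let $B_0=\varnothing$ and $B_{n+1}=B\cup B_n^*$. These sets increase, and by (i) they have measure at most $1/10$. Let $C$ be the complement of their union. Then $\mu(C)\ge9/10$, $C$ is disjoint from $B$, and if $y\in C$ then $sy\in C$ for more than four fifths of the $s\in\Lambda$.

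\medskip\noindent\textbf{Step 1: from $F(y)$ to rough approximations of $F$.}
A \emph{guess} is a number $k$ together with a function $\varphi\colon\Cantor\to2^k$ which depends on finitely many coordinates. Its \emph{error} is $\mu\{y:\varphi(y)\ne F(y)\uh k\}$. Say that the right verdict on a guess is ``accept'' if its error is at most $1/8000$, and ``reject'' if its error is at least $1/10$. Other guesses have no right verdict.

Given a guess, let $\Delta_0$ be the functional which, on oracle $F(y)$, uses the $\Theta_s$ to check whether $\varphi(sy)=F(sy)\uh k$ for all $s\in\Lambda$, and accepts or rejects accordingly. Let $\Delta_{n+1}(Z)$ run $\Delta_n(\Theta_s(Z))$ for all $s\in\Lambda$ in parallel and return any verdict given by more than half of them. If there is a right verdict, let $E_n$ be the set of $y\in C$ for which $\Delta_n(F(y))$ fails to return it. Then $\mu(E_0)\le1/10$, by a union bound or by (ii). Also $E_{n+1}\subseteq E_n^*$, since for $y\in C\setminus E_n^*$ more than three fifths of the $sy$ lie in $C\setminus E_n$. So $\mu(E_n)\le2^{-n}$.

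List the guesses and test the $n$th one with $\Delta_n$. By the Borel--Cantelli lemma, for almost every $y\in C$ only finitely many right verdicts are missed. For each $k$ there are guesses with arbitrarily small error. Therefore, for almost every $y\in C$, the real $F(y)$ computes a sequence of guesses $(k,\varphi_k)$, one for each $k$, with errors less than $1/10$.

\medskip\noindent\textbf{Step 2: from rough approximations to $F(y')$.}
Fix such a sequence. Define partial functions $\varphi_{k,n}(y')$ from $\omega$ to $2$ by setting $\varphi_{k,0}(y')=\varphi_k(y')$ and
\[
\varphi_{k,n+1}(y')(l)=i\iff\Theta_{s^{-1}}(\varphi_{k,n}(sy'),l)=i\text{ for more than half of the }s\in\Lambda.
\]
They are uniformly partial computable from $y'$ and the sequence $(\varphi_k)$. Let $E_{k,0}=\{y':\varphi_k(y')\ne F(y')\uh k\}$ and $E_{k,n+1}=E_{k,n}^*$, so that $\mu(E_{k,n})\le2^{-n}/10$. By induction on $n$, if $y'\in C\setminus E_{k,n}$ then $\varphi_{k,n}(y')$ agrees with $F(y')$ wherever it is defined. By the same induction, it is then defined at $l$ provided $k$ exceeds a bound depending only on $n$, $l$ and $y'$.

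So for each $n$ we can search for, and find, a number $k(n)$ such that $\varphi_{k(n),n}(y')$ is defined on all of $\{0,\dots,n\}$ for a set of $y'$ of measure greater than $1/2$. The $y'\in C$ for which this happens for infinitely many $n$ form a set of positive measure. Almost all of them lie in only finitely many of the sets $E_{k(n),n}$, and for those, $F(y')$ is computable from $y'$ and $(\varphi_k)$.

\medskip
We have shown that $F(y')\le_T F(y)\oplus y'$ holds on a set of pairs of positive measure. The property is invariant under finite changes, so it holds almost everywhere.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:random}]
We may assume that $f$ is increasing. Let $z$ lie in a cone on which $f(x)\ge_T x$, so that $F(y)\equiv_T f(z\oplus y)$ in Lemma~\ref{lem:learn}. Applying the lemma four times, for almost every triple $(y,a,c)$ we have
\begin{align*}
F(y\oplus a)&\le_T F(c)\oplus y\oplus a\le_T F(y)\oplus a\oplus c,\\
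F(y)&\le_T F(c)\oplus y\le_T F(y\oplus a)\oplus c.
\end{align*}
By (F1) we can drop $c$ on the right. So for almost every $y$, the real $x=z\oplus y$ has the property in the theorem. The set of reals with this property is Borel and Turing-invariant, and we have just seen that it meets every cone.
\end{proof}

From now on, $z_0$ denotes a base for the cone given by Theorem~\ref{thm:random}.

\section{Towers}\label{sec:towers}

In this section we will describe the kind of object we are going to build, and show how to carry out one round of its construction.

\subsection{Slots and addresses}

We think of a real $w$ as six interleaved reals, whose $k$th bits occupy positions $6k,\dots,6k+5$. The first is the \term{code} of $w$ and the second is its \term{payload}. The other four are its \term{slots} $w[d]$, for $d\in D$. Slots have slots of their own, so we can define $w[s]$ for $s\in D^{<\omega}$ by $w[\varnothing]=w$ and $w[sd]=w[s][d]$. An element $a$ of $D^\omega$ is an \term{address}. Following it into a real $x$ and collecting the codes we meet gives the real
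\[
\sigma(x,a)=\bigoplus_m\,\bigl(\text{the code of }x[a\uh m]\bigr).
\]

\begin{definition}
A \term{step} with code $c$ consists of a number $j\in\{1,2\}$ and maps $g_+,g_-\colon\Cantor\to\Cantor$ such that, for each sign $\ast$ and all $u$ and $k$,
\begin{itemize}
\item $g_\ast(u)$ has code $c$ and has $u$ in slot $(j,\ast)$, and
\item $g_\ast(u)\uh6k$ depends only on $u\uh k$.
\end{itemize}
A \term{tower} is a sequence of steps $(j_m,g_{m,+},g_{m,-})$ with codes $c_m$, for $m\in\omega$.
\end{definition}

Call $t\in\{+,-\}^m$ a \term{label} of level $m$. Once the first $m$ steps of a tower are known, we can define
\[
x_t(w)=g_{0,t(0)}\circ\dots\circ g_{m-1,t(m-1)}(w)\quad\text{and}\quad a_t=\bigl((j_k,t(k))\bigr)_{k<m}.
\]
Note that $x_t(w)[a_t]=w$.

The first bit of $g_\ast(u)$ does not depend on $u$, so the first $6^k$ bits of a composition of $k+1$ such maps do not depend on its argument. Hence, given a tower and $r\in\Omega$, there is a unique sequence of reals $w_m(r)$ satisfying
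\[
w_m(r)=g_{m,r(m)}(w_{m+1}(r)).
\]
The map $r\mapsto w_m(r)$ is continuous and $\F_m$-measurable. We put
\[
x_r=w_0(r),\qquad a_r=\bigl((j_m,r(m))\bigr)_{m\in\omega},\qquad\sigma=\bigoplus_mc_m.
\]
Then $x_r=x_{r\uh m}(w_m(r))$ for every $m$, and $\sigma(x_r,a_r)=\sigma$.

\subsection{Good labels}

For a pair of indices $e=(e_0,e_1)$, let $Q_e$ be the Borel set of pairs $(x,a)$ such that
\[
\Phi_{e_0}(f(x)\oplus a)=f(\sigma(x,a))\quad\text{and}\quad\Phi_{e_1}(f(\sigma(x,a))\oplus a)=f(x).
\]

\begin{definition}
A label $t$ of level $m$ is \term{$e$-good} at $w$ if $\mu_{x_t(w)}(Q_e\mid a_t)>15/16$. Let $B_{e,m}$ be the set of $w$ at which at most half of the labels of level $m$ are $e$-good.
\end{definition}

Fix a countable ordinal $\alpha_0\ge1$ such that all of the sets $\{x:\mu_x(Q_e\mid s)>15/16\}$ are $\Del_{\alpha_0}$. Then $B_{e,m}$ is $\Sig_{\alpha_0}$, whichever tower we build. Our goal will be to put $w_m(r)$ into $B_{e,m}$ infinitely often while keeping $a_r$ random relative to $x_r$.

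\subsection{The game for one round}

Suppose that a martingale $M$ and the first $m$ steps of a tower are given. The average logarithmic gain of $M$ on the next letter $d$ of the address is
\[
G(w,d)=2^{-m}\sum_{t\in\{+,-\}^m}\log\frac{M_{x_t(w)}(a_td)}{M_{x_t(w)}(a_t)}.
\]
By the inequality of arithmetic and geometric means,
\begin{equation}\label{eq:fair}
\sum_{d\in D}\exp G(w,d)\le4.
\end{equation}

The next lemma is easiest to understand when $n=1$. It then says that we can choose the next step so that $M$ loses a little, except where we land in $B_{e,m}$, and there it gains at most an arbitrarily small amount. The additional sets $Y_i$ will let us call off the attack under conditions of lower Borel rank.

\begin{lemma}\label{lem:round}
Suppose $f$ is not standard, and let $c_m$ be any real. Let $1\le\gamma_1<\dots<\gamma_n<\omega_1$, let $K_1,\dots,K_n$ be positive integers, and let $Y_i\subseteq\Cantor$ be $\Sig_{\gamma_i}$ sets with $Y_n=B_{e,m}$ for some $e$. Then there are a step $(j,g_+,g_-)$ with code $c_m$, a function $\iota\colon\Cantor\to\{1,\dots,n\}$ and sets $P_+,P_-\subseteq\Cantor$ such that the following hold for all $u$, $i$ and signs $\ast$.
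\begin{enumerate}[(a)]
\item If $i<\iota(u)$ then $g_\ast(u)\notin Y_i$. If $u\in P_\ast$ then $g_\ast(u)\in Y_{\iota(u)}$.
\item The sets $\iota^{-1}(i)\cap P_\ast$ and $\iota^{-1}(i)\setminus P_\ast$ are $\Sig_{\gamma_i}$.
\item With $K=K_{\iota(u)}$,
\[
G(g_+(u),(j,+))+G(g_-(u),(j,-))\le\frac{100}K\bigl(1_{P_+}(u)+1_{P_-}(u)\bigr)-\frac2{K^2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Write each $Y_i$ as an increasing union of $\Del_{\gamma_i}$ sets $Y_i^s$, for $s\in\omega$. We define one game for each $j\in\{1,2\}$.

\medskip\noindent\textbf{Description of the game.}
Player 1 builds a real $u$, and player 2 builds reals $y_0,y_1,y_2,\dots$. On turn $k$, player 1 plays $u(k)$, and then player 2 extends $y_0,\dots,y_{k+1}$ to length $6(k+1)$. We write $w_+=y_0$ and $w_-=y_1$. Player 2 is required to give $w_\ast$ the code $c_m$ and to copy $u$ into its slot $(j,\ast)$.

\medskip\noindent\textbf{Winning condition.}
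Let $\iota$ be the least $i$ such that some $y_l$ lies in $Y_i$. If there is none, player 2 loses. Otherwise let $s$ be least such that $y_l\in Y_\iota^s$ for some $l\le s+1$, and call $w_\ast$ \emph{charged} if $w_\ast\in Y_\iota^s$. With $K=K_\iota$, player 2 wins if
\[
G(w_+,(j,+))+G(w_-,(j,-))\le\frac{100}K\cdot\#\{\ast:w_\ast\text{ is charged}\}-\frac2{K^2}.
\]

This game is Borel. Suppose player 2 has a winning strategy for some $j$. Let $g_\ast(u)$ and $\iota(u)$ be the values of $w_\ast$ and $\iota$ when this strategy is played against $u$, and let $P_\ast$ be the set of $u$ for which $w_\ast$ is charged. Then (a) and (c) are immediate. For (b), note that each $y_l$ is a continuous function of $u$. The condition $\iota(u)\ge i$ is trivial if $i=1$ and is $\Pig_{\gamma_{i-1}}$ otherwise. Each of the two sets in (b) is the intersection of this condition with a union, over $s$, of $\Del_{\gamma_i}$ sets.

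So it is enough to refute the assumption that player 1 has winning strategies for both values of $j$.

\medskip\noindent\textbf{Combining the strategies.}
Let $L>2\max_iK_i$, and let $\rho_2,\rho_3,\dots$ computably list the words in $\pi_1^{\pm1},\pi_2^{\pm1}$. We define reals $w_v$ for all $v\in V_L$ simultaneously. The code of $w_v$ is $c_m$ and its payload is $v$. On the edge from $v$ to $\pi_jv$ we play game $j$. Player 1 follows the winning strategy, and player 2 plays
\[
w_+=w_v,\qquad w_-=w_{\pi_jv},\qquad y_l=w_{\rho_lv}\ \text{ for }l\ge2.
\]
The real produced by player 1 is written into slot $(j,+)$ of $w_v$ and slot $(j,-)$ of $w_{\pi_jv}$. Each slot is filled by exactly one edge. Player 1's move on turn $k$ depends only on the first $6k$ bits of finitely many of the reals $w_{v'}$. So this recursion makes sense, and $v\mapsto w_v$ is computable from $c_m$ and the two strategies. Player 2's moves are legal, and player 1 wins on every edge.

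\medskip\noindent\textbf{Case 1: no $w_v$ lies in any $Y_i$.}
Put $T=\{+,-\}^m$ and $X(v,t)=x_t(w_v)$, and call $t$ good at $v$ if it is $e$-good at $w_v$. We claim that this is a uniform system. Its first property is clear, and the second holds because $w_v\notin B_{e,m}$. For the third, let $t$ be good at $v$ and $t'$ good at $\pi_jv$, and put
\[
x=X(v,t),\quad x'=X(\pi_jv,t'),\quad s=a_t(j,+),\quad s'=a_{t'}(j,-).
\]
The codes met along $s$ in $x$ and along $s'$ in $x'$ begin with $c_0,\dots,c_m$, and $x[s]=x'[s']$. Hence $\sigma(x,sa)=\sigma(x',s'a)$ for every $a$. Since $D$ has four elements, $\mu_x(Q_e\mid s)$ and $\mu_{x'}(Q_e\mid s')$ both exceed $3/4$. So for a set of $a$ of measure greater than $1/2$,
\[
f(x')=\Phi_{e_1}\bigl(\Phi_{e_0}(f(x)\oplus sa)\oplus s'a\bigr).
\]
We can therefore compute each bit of $f(x')$ from $f(x)$, by waiting until a set of $a$ of measure greater than $1/2$ agrees on it. This procedure depends only on $j$, $t$ and $t'$. The argument for $\pi_j^{-1}$ is symmetric. So $f$ is standard by Proposition~\ref{prop:uniform}, a contradiction.

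\medskip\noindent\textbf{Case 2: some $w_v$ lies in some $Y_i$.}
Take $i$ least, then $s$ least, such that $w_{v_0}\in Y_i^s$ for some vertex $v_0$. Put $K=K_i$. On every edge of the component of $v_0$ we have $\iota=i$, and on the edge from $v_0$ to $\pi_1v_0$ the real $w_+$ is charged.

Give an edge the weight $\max(K-l,0)^2$, where $l$ is the distance from $v_0$ to its nearer endpoint. For $d\in D$, let $q_{v,d}$ be the weight of the edge which fills slot $d$ of $w_v$, and consider the finite sum
\[
W=\sum_v\sum_{d\in D}q_{v,d}\,G(w_v,d).
\]
Only the vertices within distance $K$ of $v_0$ contribute, and there are at most $5K$ of them. So at most $10K$ edges have positive weight. Each weight is at most $K^2$, with equality on the edges at $v_0$. Grouping the terms of $W$ by edges and using that player 1 wins on each edge, we get
\[
W>\frac{100}K\cdot K^2-\frac2{K^2}\cdot10K\cdot K^2=80K.
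\]

Now group the terms by vertices. Fix $v$, write $q_d=q_{v,d}$, and suppose that the mean $\bar q$ of these four numbers is positive. For $q\ge0$ and any real $G$ we have $qG\le q\log(q/\bar q)-q+\bar q\exp G$. Summing over $d$ and using \eqref{eq:fair},
\[
\sum_dq_d\,G(w_v,d)\le\sum_dq_d\log\frac{q_d}{\bar q}\le\sum_d\frac{(q_d-\bar q)^2}{\bar q}.
\]
For some integer $k\ge0$, each $q_d$ is either $k^2$ or $(k+1)^2$. If they are all equal then the right side is $0$. If not, then $\sum_d(q_d-\bar q)^2\le(2k+1)^2$ and $\bar q\ge(k+1)^2/4$, so the right side is at most $16$. Hence $W\le16\cdot5K=80K$, a contradiction.
\end{proof}

\section{Scheduling the Rounds}\label{sec:schedule}

In this section we will use Lemma~\ref{lem:round} infinitely many times to prove the following theorem.

\begin{theorem}\label{thm:tower}
Suppose $f$ is not standard, and let $N\subseteq\Cantor\times D^\omega$ be a Borel set all of whose sections $N_x$ are null. Then there is a tower such that
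\begin{enumerate}
\item $c_0\ge_T z_0$ and the tower is computable from $\sigma$,
\item $(x_r,a_r)\notin N$ for almost every $r$, and
\item for every $e$, with positive probability $w_m(r)\in B_{e,m}$ for infinitely many $m$.
\end{enumerate}
\end{theorem}

Here is the idea. Suppose we attack $e$ again and again with the same value of $K$. Each failure costs the martingale a fixed amount, so some attack succeeds. At that point we must stop, since each success lets the martingale gain. As we cannot see which attack succeeded, we make later attacks conditional on the failure of earlier ones, using a second set $Y_i$ in Lemma~\ref{lem:round}. Calling off an attack in this way also has a price, so we face the same problem again, but now at a lower Borel rank. At rank 1 we can simply wait and see.

There is one more complication. A round can turn out differently for different $r$, but it is only useful if most labels agree about what it is for. We will get agreement by letting the pairs $(x_r,a_r)$ vote on statements about $\sigma$, which is the same for all of them.

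\subsection{Events and gates}

Step $m$ of the tower will be chosen in \term{round $m$}. A set of \term{level $m$} is a subset of $\{+,-\}^m\times\Cantor$. We identify it with its preimage at level $m+1$ under the map $(t\ast,u)\mapsto(t,g_{m,\ast}(u))$. Once the tower is complete, it determines the set of those $r\in\Omega$ for which it contains $(r\uh m,w_m(r))$.

\begin{definition}
An \term{event of class $\beta$} is an increasing sequence $A=(A^m)_{m\in\omega}$, where $A^m$ is a $\Sig_\beta$ set of level $m$ which is specified before round $m$. We also write $A$ for the union of the subsets of $\Omega$ determined by the $A^m$.
\end{definition}

Events of class $\beta$ are closed under finite intersections and countable unions, taken level by level. Statements about inclusion, disjointness and probability of events always refer to subsets of $\Omega$.

A \term{gate} $\kappa$ consists of a class $\gamma$, a positive integer $K_\kappa$, and a rule which specifies a $\Sig_\gamma$ \term{blocking set} of reals before each round. There will be countably many gates, and we choose the numbers $K_\kappa$ so that
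\begin{equation}\label{eq:budget}
\sum_\kappa 200/K_\kappa\le1.
\end{equation}
In round $m$ we will apply Lemma~\ref{lem:round} to a finite list of gates of increasing classes, with their blocking sets as the $Y_i$. If $\kappa$ is the $i$th gate on the list then, writing $u=w_{m+1}(r)$, we define
\begin{align*}
\Pay(\kappa,m)&=\{r:\iota(u)=i\text{ and }u\in P_{r(m)}\},\\
\Refund(\kappa,m)&=\{r:\iota(u)=i\text{ and }u\notin P_{r(m)}\},\\
\Pass(\kappa,m)&=\{r:\iota(u)>i\}.
\end{align*}
If $\kappa$ is not on the list, these sets are empty. They are $\F_m$-measurable, and they are given by sets of level $m+1$, so we may regard them as events. By Lemma~\ref{lem:round}(b), the first two have the class $\gamma$ of $\kappa$, and the third has class $\gamma+1$.

\subsection{Votes}

In section~\ref{sec:tasks} we will define countably many events. Their names and classes depend only on $\alpha_0$, so we may refer to them now. We will choose the code $c_m$ to be the join of
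\begin{itemize}
\item the real $z_0$,
\item a table describing step $m-1$, if $m>0$, and
\item for each event $A$, a parameter for $A^m$ in a fixed universal set of the class of $A$.
\end{itemize}
Fix the coding so that every real $\sigma'$ can be read in this way, as describing some tower and some sets $A^m$. The reals $w_m(r)$ of that tower depend continuously on $(\sigma',r)$. So if $A$ has class $\beta$, then by (F2) the set of $\sigma'$ according to which $\Pr(A)>q$ is $\Sig_\beta$.

A \term{question of class $\beta$} consists of a \term{tolerance} $\theta>0$ and two statements, numbered $0$ and $1$. Each statement is a finite conjunction of inequalities $\Pr(A)>q$, with $A$ an event of class $\beta$. The statements define two $\Sig_\beta$ sets of reals $\sigma'$. Reduce these to disjoint $\Sig_\beta$ sets $E_0$ and $E_1$ with the same union, and let $E_2$ be the complement of that union. The \term{answer} to the question is the $i$ such that the real $\sigma$ of our tower lies in $E_i$. If the answer is $i<2$ then statement $i$ is true, and if it is $2$ then both statements are false.

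We will use a countable list of questions, again depending only on $\alpha_0$. Assign distinct positive integers $l$ to them so that $3/l<\theta$. For a given question, put $\eta=8^{-l}/3$ and
\[
p_i(x,s)=\mu\{a:\sigma(x,sa)\in E_i\}.
\]
For $i<2$, say that $(x,s)$ \term{votes} for $i$ if $p_i(x,s)>1-\eta$ and $p_i(x,s')>\eta$ for all $s'\subseteq s$. Define voting for $2$ in the same way, with $\ge$ in place of $>$ both times. Say that $(x,a)$ votes for $i$ if $(x,a\uh k)$ does for some $k$.

A pair $(x,a)$ votes at most one way. Indeed, if it cast two different votes, then at the shorter of the two strings one $p_i$ would be at least $1-\eta$ and another at least $\eta$, with one inequality strict. So the three sets
\[
V_i=\{r:(x_r,a_r)\text{ votes for }i\}
\]
are pairwise disjoint. We regard $V_i$ as the event whose $m$th level consists of the $(t,w)$ such that $(x_t(w),a_t\uh k)$ votes for $i$ for some $k\le m$. By (F2), $V_0$ and $V_1$ have class $\beta$ and $V_2$ has class $\beta+1$.

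Say that $(x,a)$ \term{errs} on the question if it does not vote for the $i$ with $\sigma(x,a)\in E_i$. For fixed $x$ and $i$, consider the set of $a$ with $\sigma(x,a)\in E_i$. Its members for which $p_i(x,a\uh k)\le\eta$ for some $k$ form a set of measure at most $\eta$, and by L\'evy's zero-one law $p_i(x,a\uh k)\to1$ for almost all of its members. So for every $x$, the set of $a$ such that $(x,a)$ errs has measure at most $3\eta=8^{-l}$.

Let $N_l$ be the union of $N$ with the set of pairs which err on the question numbered $l$, if there is one. \emph{We let $M$ be the martingale given by Lemma~\ref{lem:martingale} for these sets.} Note that $M$ is fixed before the first round.

\subsection{Tasks}\label{sec:tasks}

A \term{task} $\tau$ is given by the following data:
\begin{itemize}
\item a class $\beta\ge1$ and rational numbers $0<\varepsilon\le1/8$ and $\theta>0$,
\item a nonempty finite list of \term{upper gates}, with strictly increasing classes, all at least $\beta$, and
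\item an event $A$ of class $\beta$, whose elements we call \term{applicants}.
\end{itemize}
Certain rounds will \term{belong} to $\tau$. In each of them, the list of gates ends with the upper gates of $\tau$. For such a round $m$, let $U_m$ be the set of $r$ for which $\iota(w_{m+1}(r))$ is the position of an upper gate of $\tau$. For other $m$, let $U_m=\varnothing$. The set $U_m$ is $\F_m$-measurable.

The task produces events $S_m$ (the applicants \term{served} in round $m$) and $R$ (the applicants \term{released}), all of class $\beta$. Writing $S=\bigcup_mS_m$, we will prove that they have the following properties.
\begin{enumerate}[(T1)]
\item The events $R,S_0,S_1,\dots$ are pairwise disjoint subsets of $A$.
\item $S_m\subseteq U_m$, and $\Pr(S_m\mid\F_m)\ge1-4\varepsilon\ge1/2$ on $U_m$.
\item If $\Pr(A)>1-\varepsilon$, then $\Pr(S)\ge\varepsilon/16$ and $\Pr(A\setminus(S\cup R))\le\theta$.
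\end{enumerate}
Thus a task reaches its upper gates only a bounded number of times on average, but it does reach them if nearly everyone applies. The definition is by recursion on $\beta$.

\subsubsection*{Tasks of class 1}

The task is \term{ready} before round $m$ if no round has belonged to it so far, and at least a fraction $1-2\varepsilon$ of the labels $t$ of level $m$ satisfy $\{t\}\times\Cantor\subseteq A^m$. A ready task may be given round $m$. In that case the list of gates for the round is exactly its list of upper gates, and we put $S_m=A$, starting from level $m+1$. All other $S_k$, and $R$, are empty.

\subsubsection*{Tasks of class $\beta>1$}

Fix ordinals $1\le\gamma_0\le\gamma_1\le\dots<\beta$ such that every ordinal below $\beta$ is at most some $\gamma_p$. As soon as $A^k$ is specified, write it as a countable union of \emph{pieces}, each of which is $\Pig_{\gamma_p}$ for some $p$. Among the first $m$ pieces of each of $A^0,\dots,A^m$, take those which are $\Pig_{\gamma_p}$, and let $Z_{p,m}$ be their union, viewed at level $m$. For each $p$, the task has a new gate $\kappa_p$ of class $\gamma_p$, whose blocking set before round $m$ is
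\[
\{w:\text{the fraction of labels $t$ with $(t,w)\in Z_{p,m}$ is less than }1-2\varepsilon\}.
\]

Put $\delta=\varepsilon/8$. For each string $\xi\in2^{<\omega}$, with $p$ denoting the number of ones in $\xi$, we define events $A_\xi$ and $H_\xi$ of class $\gamma_p$. Informally, $A_\xi$ consists of those who are about to try the gate $\kappa_p$, and $H_\xi$ of those who have paid at $\kappa_p$ and are waiting for $\kappa_{p+1}$. We begin with $A_\varnothing=\Omega$, the event which is full at every level, and $H_\varnothing=\varnothing$.

Given $A_\xi$ and $H_\xi$, let $\tau_\xi$ be the task of class $\gamma_p$ with parameters $\varepsilon/2$ and $\theta_\xi=2^{-|\xi|-2}\min(\theta,\delta)$, with applicants $A_\xi$, and whose upper gates are $\kappa_p$ followed by the upper gates of $\tau$. Let $S_{\xi,m}$ and $R_\xi$ be the events it produces, and put
\begin{align*}
A'_\xi&=R_\xi\cup\bigcup_m\bigl(S_{\xi,m}\cap\Refund(\kappa_p,m)\bigr),\\
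H'_\xi&=H_\xi\cup\bigcup_m\bigl(S_{\xi,m}\cap\Pay(\kappa_p,m)\bigr),\\
X_{\xi,m}&=S_{\xi,m}\cap\Pass(\kappa_p,m).
\end{align*}
Now ask the question of class $\gamma_p$, with tolerance $\theta_\xi$, whose statements are
\begin{align*}
0\colon&\quad\Pr(A'_\xi)>1-3\delta,\\
1\colon&\quad\Pr(A'_\xi\cup H'_\xi)>1-2\delta\ \text{ and }\ \Pr(H'_\xi)>\delta.
\end{align*}
Note that if both are false then $\Pr(A'_\xi\cup H'_\xi)\le1-2\delta$. Let $V_{\xi,0},V_{\xi,1},V_{\xi,2}$ be the events of voting each way. They mean, respectively, ``try the same gate again'', ``move to the next gate'' and ``stop''. Accordingly, we define
\[
A_{\xi0}=A'_\xi\cap V_{\xi,0},\quad H_{\xi0}=H'_\xi\cap V_{\xi,0},\quad A_{\xi1}=(A'_\xi\cup H'_\xi)\cap V_{\xi,1},\quad H_{\xi1}=\varnothing.
\]
A round belongs to $\tau$ if it belongs to some $\tau_\xi$. The events produced by $\tau$ are
\[
S_m=A\cap\bigcup_\xi X_{\xi,m}\qquad\text{and}\qquad R=A\cap\bigcup_\xi\bigl((A'_\xi\cup H'_\xi)\cap V_{\xi,2}\bigr).
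\]
They have class $\beta$ because $\gamma_p+1\le\beta$.

\subsubsection*{Attacks}

For each pair of indices $e$ we launch infinitely many \term{attacks} on $e$. Each attack has its own gate $\kappa$ of class $\alpha_0$, whose blocking set before round $m$ is $B_{e,m}$. It also has its own tasks $\tau_0,\tau_1,\dots$ of class $\alpha_0$. The task $\tau_k$ has parameters $1/8$ and $2^{-k-5}$, and $\kappa$ is its only upper gate. If $\tau_k$ produces $S_{k,m}$ and $R_k$, then the applicants $A_k$ of these tasks are given by
\[
A_0=\Omega,\qquad A_{k+1}=R_k\cup\bigcup_m\bigl(S_{k,m}\cap\Refund(\kappa,m)\bigr).
\]

\subsection{The construction}

Unwinding the definitions, we have countably many tasks, gates, events and questions. We treat tasks at different places in the recursion as distinct. The shape of the recursion depends only on $\alpha_0$, as promised, and the $m$th level of every event is determined by the rounds before $m$.

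List the tasks of class 1 in order type $\omega$. Before round $m$, form the $m$th levels of all events, and from them the code $c_m$. Give the round to the first ready task on the list. There always is one, since each attack has below it a task of class 1 with applicants $\Omega$. The upper gates of this task have strictly increasing classes and end with the gate of an attack. So Lemma~\ref{lem:round} applies to them, and it provides step $m$.

This defines the tower, and item 1 of Theorem~\ref{thm:tower} is clear. A task which is ready stays ready until it is given a round, so it is eventually given one.

\subsection{The price is finite}

We first check that not much is ever paid. It is important that this does not depend on the votes being correct.

\begin{lemma}\label{lem:safe}
Every task satisfies \textup{(T1)} and \textup{(T2)}, and every gate $\kappa$ satisfies $\sum_m\Pr(\Pay(\kappa,m))\le2$.
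\end{lemma}

\begin{proof}
We prove (T1) and (T2) by induction on the class. If a task of class 1 is given round $m$, then $U_m=\Omega$, and readiness says that $\Pr(A\mid\F_m)\ge1-2\varepsilon$.

Now let $\tau$ have class $\beta>1$. By (T1) for the tasks $\tau_\xi$ and induction on $\xi$, the events $A_\xi$ and $H_\xi$ are disjoint, and $A'_\xi$, $H'_\xi$ and the $X_{\xi,m}$ are pairwise disjoint subsets of $A_\xi\cup H_\xi$. The votes divide $A'_\xi\cup H'_\xi$ among the successor $\xi0$, the successor $\xi1$ and stopping, without overlap. So for each $r$, the strings $\xi$ with $r\in A_\xi\cup H_\xi$ form a chain, and this chain ends at $\xi$ if $r\in X_{\xi,m}$ or $r\in(A'_\xi\cup H'_\xi)\cap V_{\xi,2}$. This proves (T1).

Suppose round $m$ belongs to $\tau_\xi$, where $\xi$ has $p$ ones. Then $U_m=\Pass(\kappa_p,m)$ and $S_m=A\cap S_{\xi,m}\cap U_m$. On $U_m$ we have $\Pr(S_{\xi,m}\mid\F_m)\ge1-2\varepsilon$, by (T2) for $\tau_\xi$. We also have $\Pr(A\mid\F_m)\ge1-2\varepsilon$ there, because by Lemma~\ref{lem:round}(a) the real $w_m(r)$ is outside the blocking set of $\kappa_p$. This proves (T2).

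Finally, fix $p$. As $m$ varies and $\xi$ ranges over the strings with $p$ ones, the events $S_{\xi,m}\cap\Pay(\kappa_p,m)$ are pairwise disjoint. This is because a member of one of them lies in $H'_\xi$, and hence in none of $A_{\xi0},A_{\xi00},\dots$. If round $m$ belongs to $\tau_\xi$ then, since $\Pay(\kappa_p,m)$ is $\F_m$-measurable, (T2) for $\tau_\xi$ gives
\[
\Pr(\Pay(\kappa_p,m))\le2\Pr\bigl(S_{\xi,m}\cap\Pay(\kappa_p,m)\bigr).
\]
Summing over $m$ gives the bound for $\kappa_p$. The same argument works for the gate $\kappa$ of an attack, since the events $S_{k,m}\cap\Pay(\kappa,m)$ are pairwise disjoint.
\end{proof}

\begin{lemma}\label{lem:sound}
The tower has the following properties.
\begin{enumerate}[(a)]
\item For every gate $\kappa$, $\sum_m\Pr(\Refund(\kappa,m))<\infty$.
\item $(x_r,a_r)\notin N$ for almost every $r$.
\item If a question has tolerance $\theta$ and answer $i$, then $\Pr(V_i)>1-\theta$.
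\end{enumerate}
\end{lemma}

\begin{proof}
Let $I_m=\int\log M_{x_r}(a_r\uh m)\,dr$. Then $I_m\ge0$ and $I_0\le\log2$. Averaging first over $r\uh m$ shows that $I_{m+1}-I_m$ is the integral of $G(w_m(r),(j_m,r(m)))$, where $G$ is the gain in round $m$. The sign $r(m)$ is independent of $w_{m+1}(r)$, so Lemma~\ref{lem:round}(c) gives
\[
I_{m+1}-I_m\le\sum_\kappa\Bigl(\frac{100}{K_\kappa}\Pr(\Pay(\kappa,m))-\frac1{K_\kappa^2}\Pr(\Refund(\kappa,m))\Bigr).
\]
By Lemma~\ref{lem:safe} and \eqref{eq:budget}, the positive terms add up to at most $1$ over all rounds. This proves (a), and shows that $I_m\le1+\log2$ for all $m$. By Fatou's lemma and the choice of $M$,
\[
\Pr\{r:(x_r,a_r)\in N_l\}\le\frac{1+\log2}{l\log2}\le\frac3l.
\]
Since $N\subseteq N_l$ for all $l$, this proves (b). Since $\sigma(x_r,a_r)=\sigma$ for every $r$, it also proves (c).
\end{proof}

\subsection{The attacks succeed}

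\begin{lemma}\label{lem:live}
Every task satisfies \textup{(T3)}.
\end{lemma}

\begin{proof}
We use induction on the class $\beta$. Assume $\Pr(A)>1-\varepsilon$.

Suppose $\beta=1$. If $r\in A$ then $(r\uh k,w_k(r))$ lies in the open set $A^k$ for some $k$. As $m$ grows, $r\uh m$ determines longer and longer initial segments of $w_k(r)$, whatever real is supplied at level $m$. So $\{r\uh m\}\times\Cantor\subseteq A^m$ for all large $m$. Hence the task becomes ready, it is given a round, and $S=A$.

Suppose $\beta>1$. Define a path through $2^{<\omega}$ by starting at $\varnothing$ and moving from $\xi$ to $\xi i$ if the answer to the question at $\xi$ is $i<2$. If the answer is $2$, the path ends. By Lemma~\ref{lem:sound}(c) and the form of the two statements, every $\xi$ on the path satisfies
\[
\Pr(A_\xi)>1-4\delta=1-\varepsilon/2.
\]
So the conclusion of (T3) holds for each $\tau_\xi$ on the path.

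\medskip\noindent\textbf{Case 1: the path ends at $\xi$.}
Let $X$ be the union of the events $X_{\zeta,m}$ with $\zeta\subseteq\xi$. At each $\zeta\subseteq\xi$, the applicants who are neither served nor released by $\tau_\zeta$ have probability at most $\theta_\zeta$, and so do the $r$ which fail to vote for the answer. Everyone served by $\tau_\zeta$ either pays, is refunded or passes at its first upper gate. Since $\sum_{\zeta\subseteq\xi}2\theta_\zeta\le\min(\theta,\delta)$, we get
\[
\Pr\Bigl(X\cup\bigl((A'_\xi\cup H'_\xi)\cap V_{\xi,2}\bigr)\Bigr)\ge1-\min(\theta,\delta).
\]
Therefore $\Pr(A\setminus(S\cup R))\le\theta$. Both statements at $\xi$ are false, so $\Pr(A'_\xi\cup H'_\xi)\le1-2\delta$ and hence $\Pr(X)\ge\delta$. Since $X\subseteq\bigcup_mU_m$, properties (T1) and (T2) give $\Pr(S)\ge\delta/2=\varepsilon/16$.

\medskip\noindent\textbf{Case 2: the path is infinite and has finitely many ones.}
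Then infinitely many $\tau_\xi$ on the path have the same first upper gate $\kappa_p$, and each of them serves a set of probability at least $\varepsilon/32$. But
\[
S_{\xi,m}\subseteq X_{\xi,m}\cup\Pay(\kappa_p,m)\cup\Refund(\kappa_p,m),
\]
and each round belongs to at most one $\tau_\xi$. The events $X_{\xi,m}$ are pairwise disjoint, and the probabilities of the other two kinds of events have finite sums by Lemmas~\ref{lem:safe} and~\ref{lem:sound}(a). So this case is impossible.

\medskip\noindent\textbf{Case 3: the path has infinitely many ones.}
Then for every $p$ there is a $\xi$ with $p$ ones such that $\Pr(H'_\xi)>\delta$, and so
\begin{equation}\label{eq:often}
\Pr\Bigl(\bigcup_m\Pay(\kappa_p,m)\Bigr)>\delta.
\end{equation}
Choose a finite union $Z$ of pieces of $A$ with $\Pr(Z)>1-\varepsilon$. For all large $p$ and $m$ we have $Z\subseteq Z_{p,m}$, and then Lemma~\ref{lem:round}(a) shows that $\Pr(Z\mid\F_m)<1-2\varepsilon$ on $\Pay(\kappa_p,m)$. By (F4), the probability that this inequality holds for some $m\ge k$ tends to $0$ with $k$. Each round uses at most one of the gates $\kappa_p$, so for any $k$, all but finitely many of them are unused before round $k$. This contradicts \eqref{eq:often}.
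\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tower}]
We have already checked item 1, and item 2 is Lemma~\ref{lem:sound}(b). For item 3, consider an attack on $e$, with gate $\kappa$. We claim that $\Pr(\bigcup_m\Pay(\kappa,m))\ge1/16$.

Suppose not. Since $\kappa$ is the last gate on any list, everyone served by $\tau_k$ either pays or is refunded at $\kappa$. So by (T3) and induction on $k$,
\[
\Pr(A_k)>1-\frac1{16}-\sum_{i<k}2^{-i-5}>\frac78.
\]
Hence each $\tau_k$ serves a set of probability at least $1/128$. This is impossible, because the probabilities of paying and of being refunded at $\kappa$ have finite sums. The claim follows.

By Lemma~\ref{lem:round}(a), $r\in\Pay(\kappa,m)$ implies $w_m(r)\in B_{e,m}$. There are infinitely many attacks on $e$, and they use disjoint sets of rounds. So with probability at least $1/16$ we have $w_m(r)\in B_{e,m}$ for infinitely many $m$.
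\end{proof}

\section{Martin's Conjecture for Borel Functions}

In this section we will finish the proof and give some applications.

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose $f$ is not standard. Let $N$ be the set of pairs $(x,a)$ such that either
\begin{itemize}
\item $x\ge_T z_0$ and $f(x\oplus a)\oplus a\not\equiv_T f(x)\oplus a$, or
\item for some $e$, $(x,a)\in Q_e$ but $\mu_x(Q_e\mid a\uh m)$ does not tend to $1$.
\end{itemize}
This set is Borel, and its sections are null by Theorem~\ref{thm:random} and L\'evy's zero-one law. Take the tower given by Theorem~\ref{thm:tower}.

Both $x_r$ and $\sigma$ compute $c_0$, and hence $z_0$. Also $x_r\oplus a_r\equiv_T\sigma\oplus r$, since $\sigma=\sigma(x_r,a_r)$, the address $a_r$ computes $r$, and $\sigma$ computes the tower. So for almost every $r$,
\begin{align*}
f(x_r)\oplus a_r&\equiv_T f(x_r\oplus a_r)\oplus a_r&&\text{since }(x_r,a_r)\notin N\\
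&\equiv_T f(\sigma\oplus r)\oplus a_r&&\text{since $f$ is Turing-invariant}\\
&\equiv_T f(\sigma)\oplus a_r&&\text{by Theorem~\ref{thm:random} at $\sigma$, since }r\le_T a_r.
\end{align*}
In other words, for almost every $r$ there is an $e$ with $(x_r,a_r)\in Q_e$. The least such $e$ is a measurable function of $r$, so with probability greater than $1/2$ it can be guessed from a fixed finite part of $r$. Both reductions have access to $a_r$, and so can make this guess themselves. Thus there is a single $e$ such that $\Pr\{r:(x_r,a_r)\in Q_e\}>1/2$.

By the second clause in the definition of $N$, there is a $k$ for which the set
\[
E=\{r:\text{for all }m\ge k,\ r\uh m\text{ is $e$-good at }w_m(r)\}
\]
has probability greater than $1/2$. For $m\ge k$, the fraction of labels which are $e$-good at $w_m(r)$ is at least $\Pr(E\mid\F_m)$. By (F4), this almost surely tends to $\Pr(E)>1/2$. So almost surely $w_m(r)\notin B_{e,m}$ for all large $m$, contradicting item 3 of Theorem~\ref{thm:tower}.
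\end{proof}

\subsection{Applications}\label{sec:applications}

Theorem~\ref{thm:main} also applies to Borel functions which are only invariant on a cone, since we may redefine them to be constant off that cone. The function $x\mapsto W_e^x$ is Borel, so we obtain the answer to Sacks's question.

\begin{corollary}
No Borel function which is Turing-invariant on a cone satisfies $x<_T f(x)<_T x'$ on a cone. In particular, Post's problem has no degree invariant solution.
\end{corollary}

Constant functions and iterates of the jump have uniformly invariant representatives on a cone, which gives the Borel case of Steel's conjecture.

\begin{corollary}
Every Borel Turing-invariant function agrees in degree, on a cone, with a uniformly invariant function.
\end{corollary}

Thomas~\cite{thomas} derived several statements about countable Borel equivalence relations from the Borel case of Martin's Conjecture (see also~\cite{mss}). These now hold outright. We state the best known one. Recall that $E$ is \term{weakly universal} if every countable Borel equivalence relation has a countable-to-one Borel homomorphism to $E$.

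\begin{corollary}
If $E$ is a countable Borel equivalence relation which is not weakly universal, then every Borel homomorphism from $\equiv_T$ to $E$ maps a cone into a single $E$-class.
\end{corollary}

Finally, Lutz and Siskind~\cite{ls} asked whether the Lebesgue or Baire ultrafilter on the Turing degrees is Rudin-Keisler below the Martin measure. No Borel function can witness this. By Theorem~\ref{thm:main}, such a function maps some cone either into a single degree or into the cone above $0'$, and each of these sets is null and meager.

\section{Questions}

The recursion in section~\ref{sec:tasks} relies on the fact that a $\Sig_\beta$ set is a countable union of simpler sets. So it is not enough to replace Borel determinacy by a stronger hypothesis in our proof.

\begin{question}
Assuming enough determinacy, does Martin's Conjecture hold for all Turing-invariant functions which are computable from the hyperjump on a cone?
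\end{question}

The games in Lemma~\ref{lem:round} have higher Borel rank than $f$ itself.

\begin{question}
How much determinacy is needed to prove that Post's problem has no degree invariant solution? Is this provable in second order arithmetic?
\end{question}

\end{document}
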